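# Complete Edge Asymptotics of Planar Symplectic Ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study planar symplectic ensembles near a point where the boundary of the droplet crosses the real line. For general smooth potentials and regular droplets of any topology, we show that all rescaled correlation functions have a complete asymptotic expansion in powers of $N^{-1/2}$. The leading term is the edge process found by Akemann, Byun and Kang for the Gaussian potential. We compute the first correction, which gives the exact rate of convergence. It consists of two local terms and a non-local displacement of the edge. For disconnected droplets an expansion with constant coefficients can fail. The coefficients are then quasi-periodic in $N$, and the displacement is given by a theta function.

## 1 Introduction

Ginibre [14] showed that the spectrum of a Gaussian quaternion matrix is a system of $N$ planar charges together with their mirror images in the real line. With a general potential $Q$ in place of $|\zeta|^2$, the law of the charges is proportional to

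$$\prod_{j<k}|\zeta_j-\zeta_k|^2|\zeta_j-\bar\zeta_k|^2\prod_{j=1}^N|\zeta_j-\bar\zeta_j|^2e^{-NQ(\zeta_j)}\,dA(\zeta_j),\qquad dA=\tfrac1\pi d^2\zeta. \tag{1.1}$$

These *planar symplectic ensembles* are Pfaffian point processes. As $N\to\infty$ the charges fill a compact set $S$, the droplet, with density $\frac12\Delta Q$, where $\Delta=\partial\bar\partial$; see [8].

The statistics at the points of $\partial S\cap\mathbb R$ are specific to this symmetry class. For $Q=|\zeta|^2$, Akemann, Byun and Kang [1, Theorem 2.1] proved that the rescaled correlation functions converge there and identified the limit; see also [3, 21]. The same limit has since been found in other exactly solvable models [7, 10, 11], through differential equations for the pre-kernel. The most precise result is due to Byun and Ebke [10]. For the elliptic potential they obtained the $N^{-1/2}$ correction, with error $N^{-1+o(1)}$.

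More is known for random normal matrices. Edge universality is proved in [13, 16], the first correction to the edge density is computed in [4, 20], and expansions to all orders for connected droplets are given in [12]. Theta-function oscillations across ring-shaped gaps were found in [5, 6].

In this article we extend [1, Theorem 2.1] and the edge result of [10] to general potentials, to all orders, and to droplets with any number of holes and components. No explicit skew-orthogonal polynomials are available in this generality. Instead we construct polynomials of high degree for which the skew product is tridiagonal up to an arbitrarily small error. A positivity property of the skew product then replaces any information about low degrees.

Several ingredients have precedents. An exactly tridiagonal skew product underlies the construction in [2] for weights with a three-term recurrence. Collapsing orthogonality relations onto the boundary, and correcting by $\bar\partial$-estimates, are ideas of Hedenmalm and Wennman [16, 17]. Fixing the numbers of particles in the components and then summing over them is the strategy of [9, 22] for multi-cut ensembles on the line.

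## 2 Main results

Let $Q:\mathbb C\to\mathbb R\cup\{+\infty\}$ be lower semicontinuous and finite on a set of positive area, with $Q(\bar\zeta)=Q(\zeta)$ and $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|>4$. Let $\sigma$ be the equilibrium measure of (1.1) and $S$ its support. Put

$$\check Q(\zeta)=4\int\log|\zeta-\eta|\,d\sigma(\eta)+\text{const},$$

with the constant chosen so that, quasi-everywhere, $Q\ge\check Q$ with equality on $S$.

Fix a component $\Omega$ of $\hat{\mathbb C}\setminus S$ and a point $p\in\partial\Omega\cap\mathbb R$. We assume:

- **(A1)** $\partial\Omega$ is a finite union of disjoint $C^\infty$ Jordan curves, and $S\cup\Omega$ is a neighbourhood of $\partial\Omega$.
- **(A2)** Near $\partial\Omega$, $Q$ is $C^\infty$ and $\Delta Q>0$.
- **(A3)** $Q>\check Q$ in $\Omega\cap\mathbb C$.

By regularity for the obstacle problem (see [15]), $\check Q$ is $C^1$ near $\partial\Omega$. Hence $Q-\check Q$ vanishes to second order on $\partial\Omega$.

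We write $Y=\operatorname{Im}\zeta$. Replacing $\zeta$ by $-\zeta$ if necessary, we assume that $\Omega$ lies to the right of $p$. The symbol $\partial_n$ denotes the normal derivative into $\Omega$. If $\mathbf R_{N,k}$ is the $k$-point function of (1.1) with respect to $dA$, set

$$R_{N,k}(z_1,\dots,z_k)=r_N^{2k}\,\mathbf R_{N,k}(p+r_Nz_1,\dots,p+r_Nz_k),\qquad r_N=\sqrt{\frac{2}{N\Delta Q(p)}}.$$

For an anti-symmetric function $\kappa$ write

$$\mathcal R_k(\kappa)=\prod_{j=1}^k(\bar z_j-z_j)e^{-2|z_j|^2}\ \operatorname{Pf}\begin{bmatrix}\kappa(z_j,z_l)&\kappa(z_j,\bar z_l)\\ \kappa(\bar z_j,z_l)&\kappa(\bar z_j,\bar z_l)\end{bmatrix}_{j,l=1}^k.$$

Let $f_z(u)=\frac12\operatorname{erfc}(\sqrt2(z-u))$, and for a function $P(z,u)$ define

$$\kappa[P](z,w)=\sqrt\pi\,e^{z^2+w^2}\iint_{u,u'<0}\operatorname{sgn}(u-u')f_z'(u)f_w'(u')\big(1+P(z,u)+P(w,u')\big)\,du\,du'.$$

Then $\kappa[0]$ is the pre-kernel $\kappa^{\mathbb R}_{\rm edge}$ of [1, Theorem 2.1].

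Finally, write $\hat{\mathbb C}\setminus\Omega=D_0\sqcup\dots\sqcup D_d$ with $p\in\partial D_0$. Each $D_i$ is either a closed Jordan domain symmetric about $\mathbb R$, or a mirror pair of closed Jordan domains that do not meet $\mathbb R$. Put $\Gamma_i=\partial D_i$, $\tau_i=\sigma(D_i)$ and $\boldsymbol\tau=(\tau_1,\dots,\tau_d)$.

**Theorem 2.1.** *Assume (A1)–(A3). There are functions $R_k^{(j)}(z_1,\dots,z_k;\mathbf v)$, independent of $N$ and smooth in $\mathbf v\in\mathbb R^d/\mathbb Z^d$, such that for all $k$ and $J$,*

$$R_{N,k}=\mathcal R_k\big(\kappa^{\mathbb R}_{\rm edge}\big)+\sum_{j=1}^{J-1}N^{-j/2}R_k^{(j)}(\,\cdot\,;N\boldsymbol\tau)+O(N^{-J/2}),$$

*uniformly on compact subsets of $\mathbb C^k$. If $S$ is connected, then $d=0$ and the coefficients do not depend on $N$.*

The first correction involves three numbers. Two are local: the curvature $\gamma$, defined by $\operatorname{Re}\zeta=p-\frac12\gamma Y^2+O(Y^4)$ on $\partial\Omega$ near $p$, and $\delta=\partial_n\log\Delta Q(p)$.

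For the third, let $F^\Omega$ denote the Poisson extension to $\Omega$ of a function $F$ on $\partial\Omega$. Put

$$L=\tfrac12\log\Delta Q-\log|Y|,\qquad \ell_i=\frac1{8\pi}\oint\partial_nL^\Omega\,ds,$$

where the integral is over curves in $\Omega$ close to $\Gamma_i$. Let $\nu_{\mathbf t}$ be the signed measure on $\partial\Omega$ that has mass $t_i$ on $\Gamma_i$ and whose logarithmic potential is constant on each $\Gamma_i$. Set

$$\varpi_{\mathbf t}(\zeta)=4\int\log|\zeta-\eta|\,d\nu_{\mathbf t}(\eta),\qquad I(\mathbf t)=\iint\log\frac1{|\zeta-\eta|}\,d\nu_{\mathbf t}\,d\nu_{\mathbf t}.$$

For $\mathbf t\in\mathbb R^d$ we take $t_0=-t_1-\dots-t_d$. Then $I$ is a positive definite quadratic form. With $\boldsymbol\ell=(\ell_1,\dots,\ell_d)$, define

$$\mathbf m(\mathbf v)=\frac{\sum_{\mathbf t\in\mathbb Z^d-\mathbf v}\mathbf t\,e^{-2I(\mathbf t)}}{\sum_{\mathbf t\in\mathbb Z^d-\mathbf v}e^{-2I(\mathbf t)}},\qquad b_N=\partial_n\Big(L^\Omega+\log|\cdot-p|+\varpi_{\mathbf m(N\boldsymbol\tau+\boldsymbol\ell)}\Big)(p). \tag{2.1}$$

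The derivative exists because $L+\log|\cdot-p|$ is smooth on $\partial\Omega$ near $p$. For $d=0$ the last term in $b_N$ is absent.

**Theorem 2.2.** *Under (A1)–(A3) we have, uniformly on compact sets,*

$$R_{N,k}=\mathcal R_k\big(\kappa[r_NP_{b_N}]\big)+O(N^{-1}),$$

*where*

$$P_b(z,u)=\gamma\Big(\tfrac23(z-u)^3-\tfrac34(z-u)\Big)+\delta\Big(\tfrac23\big(u^3-(\operatorname{Re}z)^3\big)+\tfrac14u\Big)+\tfrac b2(z-u).$$

**Corollary 2.3.** *On any closed disc, $\sup|R_{N,1}-\mathcal R_1(\kappa^{\mathbb R}_{\rm edge})|$ is comparable to $N^{-1/2}(|\gamma|+|\delta|+|b_N|)$, up to an error $O(N^{-1})$. In particular, the rate of convergence is exactly $N^{-1/2}$ whenever $(\gamma,\delta)\ne(0,0)$.*

**Remark 2.4.** (i) Since $4(z-u)f_z'=f_z''$, the term with $b_N$ moves the edge into $\Omega$ by $b_N/(4N\Delta Q(p))$.

(ii) If $Pf_z'=\partial_u(Tf_z')$ for a polynomial $T(z,u)$, integration by parts gives

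$$\frac{\kappa[P]-\kappa[0]}{\sqrt\pi e^{z^2+w^2}}=T(z,0)f_z'(0)f_w(0)-T(w,0)f_w'(0)f_z(0)-2\int_{-\infty}^0\big(T(z,u)-T(w,u)\big)f_z'f_w'\,du. \tag{2.2}$$

For $\delta=0$ we can take $T=\gamma(\frac16(z-u)^2-\frac5{48})+\frac b8$. Then $\kappa[P_b]-\kappa[0]$ equals

$$\frac{e^{z^2+w^2}}{12\sqrt2}\Big[\big(2\gamma z^2-\tfrac54\gamma+\tfrac32b\big)e^{-2z^2}\operatorname{erfc}(\sqrt2w)+2\gamma\sqrt{\tfrac2\pi}\,we^{-2z^2-2w^2}-(z\leftrightarrow w)\Big]. \tag{2.3}$$

(iii) Cusps and double points of $\partial\Omega$, and points of $\Omega$ where $Q=\check Q$, are not treated here.

**Example 2.5.** For $Q=(|\zeta|^2-\tau\operatorname{Re}\zeta^2)/(1-\tau^2)$ we have $\delta=0$, $r_N\gamma=N^{-1/2}(\frac{1+\tau}{1-\tau})^{3/2}$ and $b_N=\gamma(\frac12+\frac{1-\tau}{1+\tau})$. Then (2.3) gives exactly the correction found in [10, Theorem 1.2].

**Example 2.6.** Let $Q$ be radial and let $\Omega=\{\rho_1<|\zeta|<\rho_2\}$ be a gap in the droplet. Then $d=1$, $I(t)=t^2\log(\rho_2/\rho_1)$, and $\mathbf m$ is a non-constant periodic function. If $\tau_1$ is irrational, $b_N$ has no limit. So the dependence on $N\boldsymbol\tau$ in Theorem 2.1 cannot be removed.

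## 3 Skew-orthogonal polynomials and a priori estimates

In this section we collect the estimates needed later. Throughout, $\varepsilon=N^{-1/2}$. A function is *symmetric* if $f^*=f$, where $f^*(\zeta)=\overline{f(\bar\zeta)}$.

### 3.1 Skew-orthogonal polynomials

Consider (1.1) with $n$ particles and with $e^{-NQ}dA$ replaced by a compactly supported measure $\mu$ with symmetric density. Let $Z_n$ be its total mass divided by $n!$. Let $\|\cdot\|$ be the norm of $L^2(\mu)$, and put

$$\chi(\zeta)=\prod_j(\zeta-\zeta_j)(\zeta-\bar\zeta_j),\qquad \langle f,g\rangle=-4i\int Yf(\zeta)g(\bar\zeta)\,d\mu.$$

Let $q_j$ be the monic skew-orthogonal polynomials and $\beta_j=\langle q_{2j+1},q_{2j}\rangle$. The pre-kernel is

$$\varkappa_n(\zeta,\eta)=\sum_{j<n}\beta_j^{-1}\big(q_{2j+1}(\zeta)q_{2j}(\eta)-q_{2j}(\zeta)q_{2j+1}(\eta)\big).$$

It satisfies $\langle\varkappa_n(\cdot,\eta),f\rangle=f(\eta)$ for $\deg f<2n$.

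By [19] (see also [1, Section 3.1] and [2]), $\beta_n=Z_{n+1}/Z_n$. Moreover, the $k$-point correlation measure is $\prod_j(\bar\zeta_j-\zeta_j)\,d\mu(\zeta_j)$ times the Pfaffian of $\varkappa_n$ at the points $\zeta_1,\bar\zeta_1,\dots,\zeta_k,\bar\zeta_k$. The definition of $Z_n$, polarisation of the case $k=1$, and comparison of leading coefficients give

$$\beta_n=\frac{4\,\mathbb E\|Y\chi\|^2}{n+1},\qquad \mathbb E[\chi(\zeta)\chi(\eta)]=\beta_n\frac{\varkappa_{n+1}(\zeta,\eta)}{\zeta-\eta},\qquad \mathbb E\chi=q_{2n}. \tag{3.1}$$

Directly from the definition of the skew product,

$$|\langle f,g\rangle|\le4\|Yf\|\,\|g\|,\qquad \operatorname{Re}\langle\zeta f^*,f\rangle=4\|Yf\|^2. \tag{3.2}$$

**Lemma 3.1.** *Let $\mathcal N(\eta)$ and $\mathcal N(\infty)$ be the largest moduli of $f(\eta)$ and of the coefficient of $\zeta^{2n-2}$, subject to $\deg f\le2n-2$ and $\|Yf\|\le1$. Let $g$ be monic of degree $2n-1$, and let $\lambda$ be the coefficient of $\zeta^{2n-1}$ in $\varkappa_n(\zeta,\eta)$. Then*

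$$4\mathcal N(\infty)^{-2}\le\beta_{n-1}\le4\|g\|^2,\qquad|\lambda|\le\mathcal N(\eta)\mathcal N(\infty),$$

$$\|Y\varkappa_n(\cdot,\eta)\|\le C\mathcal N(\eta)\big(1+\mathcal N(\infty)\|g\|\big).$$

*Here $C$ depends only on a bound for $|\eta|$ and for the support of $\mu$.*

*Proof.* Let $q=q_{2n-2}$. By (3.2),

$$4\|Yq\|^2=\beta_{n-1}=\langle g,q\rangle\le4\|g\|\|Yq\|.$$

Also $1\le\mathcal N(\infty)\|Yq\|$ and $\lambda=q(\eta)/\beta_{n-1}$. This gives the first line. Now write $\varkappa_n(\cdot,\eta)=\lambda g+f$ and pair with $\zeta f^*$. By (3.2),

$$4\|Yf\|^2\le|\eta f^*(\eta)|+|\lambda\langle g,\zeta f^*\rangle|\le C\big(\mathcal N(\eta)+|\lambda|\|g\|\big)\|Yf\|.\qquad\square$$

### 3.2 Localisation and conditioning

If $f$ is holomorphic and $\Delta\Phi\le C'N$ in $\mathbb D(\zeta,\varepsilon)$, then

$$|f(\zeta)|^2e^{-\Phi(\zeta)}\le CN^2\int_{\mathbb D(\zeta,\varepsilon)}Y^2|f|^2e^{-\Phi}\,dA. \tag{3.3}$$

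Indeed, $\log|f|^2-\Phi+C'N|\cdot-\zeta|^2$ is subharmonic, the mean of $\log Y^2$ over the disc is at least $\log\varepsilon^2-C$, and Jensen's inequality applies.

Apply (3.3) in each of $k$ variables. It shows that near $\partial\Omega$ the conditional density of $k$ particles, given the others, is $O(N^{2k})$. By the maximum principle, the conditional density of one particle is at most $CN^2Y^2e^{-N(Q-\check Q)}$ in $\Omega$.

By (A3) and the growth of $Q$, all particles therefore lie in any fixed neighbourhood of $\hat{\mathbb C}\setminus\Omega$ with probability $1-O(e^{-cN})$. Conditioning on this event changes $R_{N,k}$ by an exponentially small amount.

If $\Omega$ is bounded, we pass to the coordinate $T(\zeta)=1/(x_0-\zeta)$ with $x_0\in\Omega\cap\mathbb R$. Since $|T\zeta-T\eta|^2=|T'(\zeta)T'(\eta)||\zeta-\eta|^2$, the form of (1.1) is preserved. Both $Q$ and $\check Q$ increase by $2\log|T'|$, and the weight acquires the factor $e^{h_0}=|T'|^{-2}$. If $\Omega$ is unbounded, put $h_0=0$. In the new coordinate $L=\frac12\log\Delta Q-\log|Y|-h_0$. For total mass zero, $I$ is unchanged and $\varpi_{\mathbf t}$ changes by a constant.

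Thus we may assume that $\infty\in\Omega$ and, after adding a constant to $Q$, that $\check Q=4\log|\zeta|+o(1)$ at infinity. Let $U_i\subset U_i'\subset U_i''$ be the closed neighbourhoods of $D_i$ with three small fixed radii. Put $U=\bigcup U_i$ and $U'=\bigcup U_i'$. Our weight is now

$$d\mu=e^{-NQ+h_0}1_U\,dA\le Ce^{-N\check Q}dA.$$

Near $T(\infty)$ the inequality follows from the growth of $Q$.

Let $n_i$ be the number of particles in $U_i$ and let $\chi_i$ be the corresponding factor of $\chi$. Put

$$\check Q_i=4\int_{D_i}\log|\cdot-\eta|\,d\sigma(\eta),\qquad\psi_i=\log|\chi_i|^2-N\check Q_i,\qquad\alpha_i=4(n_i-N\tau_i).$$

Then $\psi_i$ is harmonic off $U_i$ and equals $\alpha_i\log|\zeta|+o(1)$ at infinity. Given the particles outside $U_i$, those inside form the ensemble of Section 3.1 with $n=N\tau_i+\alpha/4$ and weight

$$d\mu_h=e^{-N(Q-\check Q+\check Q_i)+h_0+h}1_{U_i}\,dA, \tag{3.4}$$

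where $\alpha=\alpha_i$ and $h=\sum_{j\ne i}\psi_j$.

We study (3.4) for all symmetric harmonic $h$ on $U_i'$ and all admissible $\alpha$ with $\sup|h|+|\alpha|\le A\log N$, where $A$ is arbitrary and fixed. A quantity has a *polynomial expansion* if for every $J$ it equals

$$\sum_{j\le J}\varepsilon^jP_j(h,\alpha)+O(\varepsilon^J)$$

uniformly in this range. Here the $P_j$ are continuous polynomials that do not depend on $N$. We use the same term for other parameters.

Write $\Omega_i=\hat{\mathbb C}\setminus D_i$, and let $G_i=\log|\zeta|-\log\operatorname{cap}D_i+o(1)$ be its Green function with pole at infinity.

### 3.3 Polynomial approximation

Let $(\mathcal O,\check Q_{\mathcal O})$ be $(\Omega,\check Q)$ or $(\Omega_i,\check Q_i)$, and let $\mathcal O^t$ be the $t$-neighbourhood of $\mathcal O$.

Suppose that $g$ is holomorphic in $\mathcal O$ and smooth up to the boundary. Extend it smoothly across $\partial\mathcal O$ by a fixed linear operator that preserves symmetry. Then $\bar\partial g$ vanishes to infinite order on $\partial\mathcal O$. Cut $\bar\partial g$ off smoothly between $\mathcal O^{\sqrt\varepsilon}$ and $\mathcal O^{2\sqrt\varepsilon}$, and subtract its Cauchy transform from $g$. The result is holomorphic in $\mathcal O^{\sqrt\varepsilon}$. The correction vanishes at infinity and is $O(N^{-\infty})$ in every $C^m$ norm.

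We make this replacement tacitly, applying it to $\log E$ for functions $E$ of exponential size. It affects the formulas below only by terms $O(N^{-\infty})$. Accordingly, $V$ denotes $Q-\check Q$ on $\Omega$, extended smoothly across $\partial\Omega$. On both sides, $V\sim2\Delta Q\operatorname{dist}(\cdot,\partial\Omega)^2$.

**Lemma 3.2.** *Fix $R>0$. Let $E$ be holomorphic and zero-free in $\mathcal O^{\sqrt\varepsilon}\cap\mathbb C$, with a pole at infinity. Suppose that $|E|^2e^{-N\check Q_{\mathcal O}}$ is*

- *at most $N^C$ on $U\cap\mathcal O^{\sqrt\varepsilon}$,*
- *at least $N^{-C}$ within distance $(R+1)\varepsilon$ of $\partial\mathcal O$,*
- *$O(N^{-\infty})$ off $\mathcal O^{\sqrt\varepsilon/2}$.*

*Let $F$ be holomorphic in $\mathcal O^{\sqrt\varepsilon}$ with $|F|\le N^C$. Then there is a polynomial $f$ such that $f/E-F$ vanishes at infinity and is $O(N^{-\infty})$ on $\mathcal O^{R\varepsilon}$, and*

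$$\int_U\big|f-FE1_{\mathcal O^{\sqrt\varepsilon}}\big|^2e^{-N\check Q_{\mathcal O}}\,dA=O(N^{-\infty}).$$

*Proof.* Let $\Phi$ equal $\log|E|^2$ in $\mathcal O$, equal $N\check Q_{\mathcal O}-(C+1)\log N$ off $\mathcal O^{\sqrt\varepsilon}$, and equal the larger of the two in between. The hypotheses make $\Phi$ subharmonic in $\mathbb C$.

Let $\vartheta$ be a cutoff equal to $1$ on $\mathcal O^{\sqrt\varepsilon/2}$ and supported in $\mathcal O^{\sqrt\varepsilon}$. Hörmander's estimate [18, Section 4.2] gives a solution of $\bar\partial w=FE\bar\partial\vartheta$ with

$$\int\frac{|w|^2e^{-\Phi}}{1+|\zeta|^2}\,dA\le2\int|FE\bar\partial\vartheta|^2e^{-\Phi}(1+|\zeta|^2)\,dA=O(N^{-\infty}).$$

Put $f=\vartheta FE-w$. Finiteness of the left side forces $w/E\to0$ at infinity, so $f$ is a polynomial. The integral bound follows from $e^{-N\check Q_{\mathcal O}}\le N^Ce^{-\Phi}$ on $U$. The pointwise bound follows from the mean value inequality and the maximum principle for $w/E$. $\square$

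Let $\mathsf f$ range over a bounded set of symmetric harmonic functions on $U'$. Put $X_{\mathsf f}=\sum_j\mathsf f(\zeta_j)-N\int\mathsf f\,d\sigma$.

**Lemma 3.3.** *Consider $N'\in\{N,N+1\}$ particles with weight $e^{\mathsf f}\mu$, and put $\mathsf M=1+\sup_\Omega(\log|\chi|^2-N'\check Q)$. Then*

$$cN^{-2}\le\beta_{N'}\le C,\qquad\mathbb Ee^{\mathsf M}\le CN^3.$$

*Moreover, $\alpha_i$, $X_{\mathsf f}$, and $\psi_i$ on compact subsets of $\mathbb C\setminus U_i$ are all $O(\mathsf M)$.*

*Proof.* In each component of $\mathbb C\setminus\Omega$ choose an interior point $a_l$, and let $\sigma_l$ be the mass of that component. Choose bounded reals $\lambda_l$ with $2N'\sigma_l+\lambda_l\in\mathbb Z$ and $\sum\lambda_l=1$. Then in $\Omega$,

$$N'\check Q+2\sum\lambda_l\log|\zeta-a_l|=\log|E|^2$$

for a single-valued $E\sim\zeta^{2N'+1}$. Lemma 3.2 gives a monic $g$ of degree $2N'+1$ with $\|g\|\le C$.

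By (3.3) and the maximum principle, $|f|^2\le CN^2e^{N'\check Q}\|Yf\|^2$ in $\Omega$ whenever $\deg f\le2N'$. Lemma 3.1 now bounds $\beta_{N'}$. Taking $f=\chi$ and using (3.1) bounds $\mathbb Ee^{\mathsf M}$.

The function $\log|\chi|^2-N'\check Q$ is harmonic off $U$, is at most $\mathsf M$, and vanishes at infinity. By Harnack's inequality it is $O(\mathsf M)$ on compact subsets of $\mathbb C\setminus U$. Green's formula on contours around the $U_i$ gives the last assertion. $\square$

## 4 Edge asymptotics for a single boundary curve

In this section $\Gamma_i$ is a single curve, $\mathcal O=\Omega_i$, and the weight is (3.4). We first construct a basis in which the skew product is tridiagonal, and then expand the pre-kernel.

Let $\phi=e^\omega$, $\omega=\rho+i\theta$, map $\mathcal O$ conformally onto $\{|\phi|>1\}$ with $\phi(\infty)=\infty$ and $\phi'(\infty)>0$. Let $\mathcal A$ be the space of symmetric functions that are holomorphic in $\mathcal O$, including at infinity, and smooth up to $\Gamma_i$.

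Define a symmetric function $E$, with a pole of order $2n$ at infinity, by $\log|E|^2=N\check Q_i+\alpha G_i-h^{\mathcal O}$. The function

$$v=h-h^{\mathcal O}+\alpha G_i$$

is linear in $(h,\alpha)$ and vanishes on $\Gamma_i$. Near $\Gamma_i$,

$$2Y|E|^2d\mu_h=\sin\theta\,e^{-NV+H}\frac{d\rho\,d\theta}{2\pi},\qquad e^H=\frac{4Ye^{h_0+v}}{|\omega'|^2\sin\theta}, \tag{4.1}$$

and $H$ is smooth. From $\Delta V=\Delta Q$ in $\Omega$ we get

$$V=a\rho^2\big(1+\tfrac13a_1\rho+O(\rho^2)\big),\qquad a=\frac{2\Delta Q}{|\omega'|^2}\Big|_{\rho=0},\qquad a_1=\partial_\rho\log\frac{\Delta Q}{|\omega'|^2}\Big|_{\rho=0}.$$

Put $\rho=\varepsilon\xi$. By (3.3), every polynomial $f$ satisfies

$$|f/E|\le CNe^{a\xi^2/2}\|Yf\|,\qquad|\xi|\le\log N. \tag{4.2}$$

Define $g_0,g_2\in\mathcal A$ by $2\operatorname{Re}g_0=H+\frac12\log(\pi/a)$ and $2\operatorname{Re}g_2=1/a$ on $\Gamma_i$. They do not depend on $(h,\alpha)$. Comparing boundary values gives

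$$|e^{-g_0}|^2=C_*^{-1}|1-\phi^{-2}|\,|\phi'|\,e^{L^{\mathcal O}},\qquad C_*=4\sqrt{2\pi}. \tag{4.3}$$

We write $g=g_0+s^2g_2$. Primes on $g$, $g_0$, $g_2$ denote derivatives in $\omega$.

### 4.1 A tridiagonal basis

Fix a large integer $M$. A quantity is *negligible* if it is $O(N^{C-M/2})$, where the exponent $C$ may depend on $A$ but not on $M$.

**Lemma 4.1.** *Let $F$ be holomorphic in $\omega$ and let $W(\xi,\theta)$ be smooth, both $2\pi$-periodic in $\theta$. Suppose that $|F(\varepsilon\xi'+i\theta)\,\partial_\theta^MW(\xi,\theta)|\le T$ whenever $|\xi'|\le|\xi|\le\log N$. Then, with $\xi$ integrated over $|\xi|\le\log N$,*

$$\iint FW\,d\xi\,d\theta=\int F(i\theta)\,\Lambda W\,d\theta+O(T\varepsilon^M\log^{M+1}N),\qquad\Lambda W=\sum_{m<M}\frac{(i\varepsilon\partial_\theta)^m}{m!}\int\xi^mW\,d\xi.$$

*Proof.* Apply Taylor's formula in $\rho$ with integral remainder. Substitute $\partial_\rho F=-i\partial_\theta F$, and integrate by parts in $\theta$ in every term, including the remainder. $\square$

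**Lemma 4.2.** *There are $\mathcal A$-valued polynomials $B_0=1,B_1,B_2,\dots$ in $(s,h,\alpha)$, independent of $N$, with the following property. Put $B_{[s]}=e^{-g}\sum_{m<M}\varepsilon^mB_m$. For $1\le l\le A\sqrt{N\log N}$ there are polynomials $e_l$ of degree $2n-l$ such that $\|e_l\|\le C$ and*

$$e_l/E=\phi^{-l}B_{[l\varepsilon]}+O(N^{-\infty})\quad\text{on }\mathcal O^{R\varepsilon}.$$

*Moreover, $\langle e_l,e_{l+1}\rangle-\varepsilon$ is negligible, and so is $\langle f,e_l\rangle/\|Yf\|$ for $\deg f\le2n-l-2$.*

*Proof.* Put $s=l\varepsilon$. For any choice of the $B_m$ and large $N$, the function $B_{[s]}=e^{-g}(1+o(1))$ is zero-free. For $|\xi|\le\log N$,

$$|\phi^{-l}B_{[s]}|^2e^{-NV+v}\asymp e^{-a(\xi+s/a)^2}.$$

The left side is $O(N^{-\infty})$ in the rest of $U_i\cap\mathcal O^{\sqrt\varepsilon}$. Apply Lemma 3.2 to $E\phi^{-l}B_{[s]}$ with $F=1$. This gives $e_l$, together with the first two properties.

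Let $\deg f\le2n-l-1$. Then $F=f\phi^l/E$ vanishes at infinity. Put $\varsigma=e^{-i\theta}-e^{i\theta}$. By (3.2) and (4.1),

$$\langle f,e_l\rangle=\frac\varepsilon{2\pi}\iint FW\,d\xi\,d\theta+O(N^{-\infty})\|Yf\|,\qquad W=\varsigma\,\overline{B_{[s]}}\,e^{-2s\xi-NV+H}.$$

We have $|\partial_\theta^MW|=O(N^Ce^{-a\xi^2+2s|\xi|})$ and $s^2\le A^2\log N$. By (4.2), Lemma 4.1 therefore applies with $T=O(N^C)\|Yf\|$.

Expand $W$ in $\varepsilon$ and evaluate the Gaussian integrals. Since $\int e^{-2s\xi-a\xi^2+H}d\xi=e^{g+\bar g}$ on $\Gamma_i$, we obtain, up to a negligible error,

$$e^{-g}\Lambda W=\sum_{m<M}\varepsilon^m\big(\varsigma\bar B_m+S_m\big). \tag{4.4}$$

Here $S_0=0$, and $S_m$ is determined by $B_0,\dots,B_{m-1}$. It is polynomial in $(s,h,\alpha)$ and smooth in $\theta$. By symmetry its Fourier coefficients $\hat S_m(j)$ are real.

Write $\bar B_m=\sum_{j\ge0}x_je^{ij\theta}$ on $\Gamma_i$, and choose

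$$x_j=\hat S_m(j+1)+\hat S_m(j+3)+\cdots,\qquad j\ge1.$$

This sequence decays rapidly, so $B_m\in\mathcal A$. With this choice, (4.4) contains no mode $e^{ij\theta}$ with $j\ge2$. The same holds after multiplication by $e^g$. Let $w(s)$ be the coefficient of $e^{i\theta}$ in that product. Then

$$\langle f,e_l\rangle=\varepsilon\,(F\phi)(\infty)\,w(s)+\text{negligible}\cdot\|Yf\|.$$

The main term vanishes if $\deg f\le2n-l-2$.

For $f=e_{l+1}$ it remains to arrange that

$$B_{[s+\varepsilon]}(\infty)\,w(s)=-1+\text{negligible}. \tag{4.5}$$

The left side is $e^{-(2s\varepsilon+\varepsilon^2)g_2(\infty)}$ times a polynomial, and its leading term is $-1$. Its coefficient of $\varepsilon^m$ is $-2x_0$ plus a polynomial in $(s,h,\alpha)$ that is already known. This determines $x_0=B_m(\infty)$ and completes the recursion. $\square$

We need $B_1$ explicitly. Put $H_1=\partial_\rho H$, $m_1=-s/a$ and $m_3=m_1^3+3m_1/(2a)$. The coefficient of $\varepsilon$ in (4.4) is

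$$\varsigma\big[\bar B_1+m_1(H_1-2\operatorname{Re}g')-\tfrac13aa_1m_3\big]+i\partial_\theta(\varsigma m_1).$$

We claim that $B_1\in\mathcal A$ is given by the boundary values

$$2\operatorname{Re}B_1=-m_1(H_1-2\operatorname{Re}g')+\tfrac13aa_1m_3+2s\,\frac{\partial_\theta(\sin\theta\operatorname{Im}g_2)}{\sin\theta}. \tag{4.6}$$

Indeed, $m_1=-2sg_2+2is\operatorname{Im}g_2$, so with (4.6) the coefficient becomes $-\varsigma B_1-2is\,\partial_\theta(\varsigma g_2)$. This has no modes with $j\ge2$, and its mode $j=1$ is $B_1(\infty)-2sg_2(\infty)$. Hence (4.5) holds to first order. These conditions determine $B_1$, which proves the claim. At $\theta=0$ the last term of (4.6) equals $4sg_2'$.

### 4.2 The pre-kernel

Let $K$ be the largest even integer below $A\sqrt{N\log N}$, and put $\hat e_l=e_l/E$.

**Proposition 4.3.** *Given $D$, if $A$ and then $M$ are large enough, we have*

$$\frac{\varkappa_n(\zeta,\eta)}{E(\zeta)E(\eta)}=\frac1\varepsilon\sum_{\substack{1\le j<l\le K\\ j\text{ odd},\ l\text{ even}}}\big(\hat e_j(\zeta)\hat e_l(\eta)-\hat e_l(\zeta)\hat e_j(\eta)\big)+O(N^{-D}) \tag{4.7}$$

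*for bounded $\zeta,\eta\in\mathcal O^{R\varepsilon}$.*

*Proof.* Below, $C_0$ denotes exponents that depend on neither $A$ nor $M$. Write

$$\varkappa_n(\cdot,\eta)/E(\eta)=\sum_{l=1}^K\lambda_le_l+f,\qquad\deg f\le2n-K-1.$$

By (4.2) and the maximum principle, $\mathcal N(\eta)\le CN|E(\eta)|$. Likewise, $\mathcal N(\infty)$ is at most $CN$ times the modulus of the leading coefficient of $e_1$. Apply Lemma 3.1 with the monic multiple of $e_1$. It shows that $\lambda_1$ and $\|Y\varkappa_n(\cdot,\eta)/E(\eta)\|$ are $O(N^{C_0})$.

Now pair with $e_l$ for $1\le l<K$, and set $\lambda_0=0$. Lemma 4.2 gives

$$\hat e_l(\eta)=\varepsilon(\lambda_{l-1}-\lambda_{l+1})+\text{negligible}\cdot\big(1+\max_j|\lambda_j|\big). \tag{4.8}$$

Since $\operatorname{Re}g_2\ge c>0$, we have $|\hat e_l|\le Ce^{-c(l\varepsilon)^2}$ on $\mathcal O^{R\varepsilon}$. Sum (4.8) and absorb the error term. This gives $\max|\lambda_j|=O(N^{C_0})$, and hence $\|Yf\|=O(N^{C_0})$.

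Put $s=K\varepsilon$. On the curve $\xi=-s/\max a$, the bound (4.2) gives $|f\phi^K/E|\le CNe^{-cs^2}\|Yf\|$. By the maximum principle, $f/E=O(N^{C_0-cA^2})$ on $\mathcal O^{R\varepsilon}$.

Solve (4.8) for the even coefficients starting from $\lambda_0=0$, and for the odd ones starting from $\lambda_{K-1}$. This yields (4.7) with one additional term $c(\eta)\Sigma(\zeta)$, where

$$\Sigma=\sum_{j\text{ odd}}\hat e_j,\qquad c(\eta)=\lambda_{K-1}-\hat e_K(\eta)/\varepsilon.$$

Anti-symmetry forces $c(\eta)\Sigma(\zeta)+c(\zeta)\Sigma(\eta)=O(N^{-D})$. At $\zeta_0=\phi^{-1}(1)$ we have $|\Sigma(\zeta_0)|\ge1$, since the main terms of the summands are positive there. Take first $\zeta=\eta=\zeta_0$, and then only $\zeta=\zeta_0$. This shows that $c(\eta)=O(N^{-D})$. $\square$

### 4.3 Expansion at the real edge

**Proposition 4.4.** *For $i=0$, the rescaled $k$-point function of (3.4) at $p$ has a polynomial expansion, uniformly on compact sets. Up to terms of order $\varepsilon^2$, it equals $\mathcal R_k(\kappa[r_NP_b])$ with*

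$$b=b(h,\alpha)=\partial_n\big(L^{\Omega_0}+v+\log|\cdot-p|\big)(p).$$

*Here the rescaling and $b$ refer to the original coordinate of Section 2.*

*Proof.* We have $\phi(p)=1$. In this proof $a$, $a_1$, $H_1$, $g_0'$ and $g_2'$ are evaluated at $p$. Put

$$\varepsilon'=2\varepsilon/\sqrt a=\omega'(p)r_N,\qquad Z=\omega/\varepsilon',\qquad s=-2\sqrt a\,u.$$

By Taylor's formula, $\phi^{-l}B_{[s]}$ equals $e^{-g_0(p)+4uZ-2u^2}$ times a series in $\varepsilon$ whose coefficients are polynomials in $(Z,u,h,\alpha)$. The remainders retain Gaussian decay in $u$. We insert this in (4.7) and remove the restriction $l\le K$, at a cost $O(N^{C_0-cA^2})$.

The indices $j$ and $l-j$ then run over the positive odd integers. So we have midpoint Riemann sums of Schwartz functions on a quadrant, and the Euler–Maclaurin formula expands them in powers of $\varepsilon^2$. The weight (4.1) and the map $z\mapsto Z$ have Taylor expansions as well. This proves the first assertion.

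For the first-order term, (4.6) gives

$$\phi^{-l}B_{[s]}=e^{-g_0(p)+4uZ-2u^2}\big(1+\varepsilon'\Pi+\cdots\big),$$

$$\Pi=-\tfrac12H_1u-g_0'(Z-u)+a_1\big(\tfrac23u^3+\tfrac14u\big)-2ag_2'\big(2u^2(Z-u)+u\big).$$

By (4.1), with $X=\operatorname{Re}Z$,

$$(\bar\zeta-\zeta)|E|^2d\mu_h=\tfrac14\varepsilon'^3(\bar Z-Z)e^{H(p)-4X^2}\Big(1+\varepsilon'\big(H_1X-\tfrac43a_1X^3\big)+\cdots\Big)dA(Z).$$

The operation $\varepsilon^{-1}\sum$ in (4.7) becomes $a\varepsilon^{-3}\iint du\,du'$, and $e^{H(p)-2g_0(p)}=\sqrt{a/\pi}$. The constants therefore combine to those of $\mathcal R_k(\kappa[0])$.

Two changes of $P$ leave $\mathcal R_k(\kappa[\varepsilon'P])$ unaltered to first order. We may add a function of $Z$ that is odd under conjugation, since it cancels in the Pfaffian. We may also add a multiple of $2u^2(Z-u)+u$, by (2.2) with $T=u^2/2$. So, in the variable $Z$, the correlation function is $\mathcal R_k(\kappa[\varepsilon'P^\circ])$ to first order, with

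$$P^\circ=\tfrac12(H_1-2g_0')(Z-u)+a_1\big(\tfrac23(u^3-X^3)+\tfrac14u\big).$$

The expressions $\Delta Q/|\omega'|^2$ and $Ye^{h_0}/|\omega'|$ are unchanged by the Möbius map of Section 3.2. We may therefore evaluate them in the original coordinate. There $\omega''(p)=-\gamma\omega'(p)$, and $Y/\sin\theta=1/\omega'$ on the real axis. By (4.1) and (4.3), on the real axis

$$H-2g_0=-2\log\omega'+\log\sinh\omega+L^{\Omega_0}+v+\text{const}.$$

Consequently

$$\omega'(p)\,a_1=\delta+2\gamma,\qquad\omega'(p)(H_1-2g_0')=\tfrac32\gamma+b.$$

Finally, with $z=x+iy$ we have $Z=z-\frac12\gamma r_Nz^2+O(r_N^2)$, and

$$(\bar Z-Z)\,dA(Z)=(\bar z-z)\big(1-3\gamma r_Nx+O(r_N^2)\big)\,dA(z).$$

Substitute this in the weighted factors $e^{-2(\operatorname{Im}Z)^2}f_Z'(u)$. The correction in the variable $z$ is $r_N$ times

$$\big(\tfrac34\gamma+\tfrac b2\big)(z-u)+(\delta+2\gamma)\big(\tfrac23(u^3-x^3)+\tfrac14u\big)+\gamma\big(4xy^2+2z^2(z-u)-\tfrac32x\big).$$

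This equals

$$P_b-\gamma\big(2u^2(z-u)+u\big)+i\gamma\operatorname{Im}\big(\tfrac43z^3+\tfrac32z\big),$$

and the last two terms may be dropped. $\square$

For $d=0$ we have $h=\alpha=0$, so Theorems 2.1 and 2.2 are proved in that case.

## 5 Several boundary curves

For $d>0$ we must average Proposition 4.4 over $(h,\alpha)$. We first compute the conditional mean of each $\psi_i$. We then determine the joint moments of the $\psi_i$ and the law of the $n_i$.

### 5.1 Exterior asymptotics

Fix any $i$ and consider (3.4). Let $\Upsilon$ be the bounded harmonic function in $\Omega_i$ whose boundary values are a constant multiple of $\operatorname{sgn}Y$, normalised by $\Upsilon=Y/|\zeta|^2+O(|\zeta|^{-2})$ at infinity.

The domain $\Omega_i$ is conformally a horizontal strip, or a strip modulo a translation when $D_i$ is a pair. In this model $\Upsilon$ is the height, and the real points form the midline. In particular, $\log|\nabla\Upsilon|$ is harmonic. Put

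$$c_i(\alpha,h)=\alpha\log\operatorname{cap}D_i-(L-h)^{\Omega_i}(\infty),$$

and define $\tilde q\sim\zeta^{2n}$ in $\Omega_i$ by

$$\log|\tilde q|^2=N\check Q_i+\log|\nabla\Upsilon|+(L-h)^{\Omega_i}+(\alpha+2)G_i+c_i(\alpha+2,h). \tag{5.1}$$

In the pair case, symmetry makes the winding number around each curve equal to $n$. So $\tilde q$ is single-valued.

**Lemma 5.1.** *The function*

$$C_*\varepsilon\,e^{c_i(\alpha+2,h)}\,\frac{\varkappa_{n+1}(\zeta,\eta)}{(\zeta-\eta)\,\tilde q(\zeta)\tilde q(\eta)}$$

*has a polynomial expansion, locally uniformly in $\Omega_i\times\Omega_i$. Its leading term $d_0$ depends only on $\Omega_i$, and $d_0(\infty,\cdot)=1$.*

*Proof.* The function is holomorphic. By Cauchy's formula it suffices to treat finite $\zeta\ne\eta$.

*One curve.* Apply Proposition 4.3 with $(n+1,\alpha+4)$. Expand $B_{[l\varepsilon]}$ in $\varepsilon$ and sum the resulting geometrically convergent series. We have $|\nabla\Upsilon|=\phi'(\infty)|\phi'|/|\phi^2-1|$, so (4.3) gives

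$$\Big(\frac{Ee^{-g_0}}{\phi^2-1}\Big)^2=\frac{\tilde q^{\,2}}{C_*\phi'(\infty)e^{c_i(\alpha+2,h)}}.$$

The assertion follows, with

$$d_0=\frac{\phi(\zeta)-\phi(\eta)}{\phi'(\infty)(\zeta-\eta)}\cdot\frac1{1-\phi(\zeta)^{-1}\phi(\eta)^{-1}}.$$

*A pair.* Let $\mathcal M$ be the space of functions that are holomorphic in $\Omega_i\cap\mathbb C$ and smooth up to $\Gamma_i$, with at most a simple pole at infinity. Fix an interior point $a_0$ of $D_i$. For $G\in\mathcal M$, Lemma 3.2 with $E=(\zeta-a_0)\tilde q$ gives a polynomial $f_G$ approximating $G\tilde q$.

Let $f=F\tilde q$ be any polynomial of degree at most $2n+1$. Apply Lemma 4.1 near each curve, in the coordinate of the strip model, as in the proof of Lemma 4.2. By (5.1), and since $V\sim2\Delta Q\operatorname{dist}^2$,

$$\frac{\langle f,f_G\rangle}{C_*\varepsilon e^{c_i(\alpha+2,h)}}=[F,G]+\sum_{1\le m<M}\varepsilon^m\oint_{\Gamma_i}F\,\mathcal D_mG\,ds+\text{negligible}\cdot\|Yf\|,$$

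where

$$[F,G]=\frac i{2\pi}\oint_{\Gamma_i}F(\zeta)G(\bar\zeta)\,\partial_n\Upsilon\,ds.$$

Each $\mathcal D_mG$ is smooth, linear in $G$ and polynomial in $(h,\alpha)$.

Map $\Omega_i$ onto an annulus $\varrho^{-1}<|w|<\varrho$, so that conjugation becomes $w\mapsto1/\bar w$. For $F$ and $G$ without poles, $[F,G]$ is a non-zero multiple of

$$\sum_lF_lG_{-l}(\varrho^{2l}-\varrho^{-2l})$$

in terms of Laurent coefficients. Green's formula gives $[\zeta,1]=1$. Hence every functional $F\mapsto\oint FT\,ds$ with smooth $T$ equals $[F,G]$ for a unique $G\in\mathcal M$, depending continuously on $T$. Evaluation at $\eta$ is such a functional, by Cauchy's formula for $F/(\zeta-a_0)^2$.

We can therefore solve the reproducing equation order by order in $\varepsilon$. This gives a polynomial $f_\eta$ of degree at most $2n+1$ such that

$$\langle f_\eta,f\rangle=f(\eta)/\tilde q(\eta)+\text{negligible}\cdot\|Yf\|.$$

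Take $f=\varkappa_{n+1}(\cdot,\zeta)/\tilde q(\zeta)$. By Lemmas 3.1 and 3.2, (3.3) and the maximum principle, $\|Yf\|\le N^C$. So $f_\eta(\zeta)/\tilde q(\zeta)$ differs negligibly from $\varkappa_{n+1}(\zeta,\eta)/(\tilde q(\zeta)\tilde q(\eta))$, which gives the expansion.

The function $G=(\zeta-\eta)d_0$ is the reproducing kernel of $[\cdot,\cdot]$. Thus $[G,1]=1$, which says that $G\sim\zeta$ at infinity. $\square$

By (3.1) and Lemma 5.1, the two quantities

$$\beta_n\big/\big(C_*\varepsilon e^{c_i(\alpha+2,h)}\big),\qquad q_{2n}/\tilde q \tag{5.2}$$

have polynomial expansions with leading term $1$.

**Lemma 5.2.** *In the ensemble (3.4), $\mathbb E\psi_i$ has a polynomial expansion, locally uniformly off $U_i'$. Its leading term is*

$$(L-h)^{\Omega_i}+\alpha G_i+c_i(\alpha,h).$$

*Proof.* For $\eta\notin U_i'$, let $\mathbb E'$ correspond to $h-\log|(\eta-\cdot)(\bar\eta-\cdot)|^2$ in place of $h$. Then

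$$\nabla\,\mathbb E\log|\chi_i(\eta)|^2=\nabla_\zeta\log\mathbb E'|\chi_i(\zeta)|^2\big|_{\zeta=\eta}.$$

We expand the right side by (3.1) and Lemma 5.1. Taking the logarithm is legitimate, since $\mathbb E|\chi_i|^2\ge|q_{2n}|^2$ implies $d_0(\zeta,\bar\zeta)\ge1$. The constant of integration is fixed by the behaviour of $\psi_i$ at infinity. This gives a polynomial expansion.

By (5.1), its leading term differs from the asserted one by a function $\Xi$ that does not depend on $(h,\alpha)$. Being a limit of such functions, $\Xi$ is harmonic and symmetric and vanishes at infinity. It therefore suffices to show that $\Xi'(x)=0$ for large real $x$.

By (3.1), $\frac d{dx}\mathbb E\log\chi_i(x)$ is the logarithmic derivative at $x$ of the polynomial $q_{2n}$ belonging to $h-2\log|\cdot-x|$. The Poisson extension of $\log|\cdot-x|$ is $\mathcal G(\cdot,x)-G_i$. Here $\mathcal G(\zeta,x)$ is the Green function of $\Omega_i$ with pole $x$, plus $\log|\zeta-x|$. From (5.1), (5.2) and the symmetry of $\mathcal G$ in its arguments,

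$$\Xi'(x)=\frac d{dx}\big(\log|\nabla\Upsilon(x)|+\mathcal G(x,x)\big).$$

The expression in parentheses is conformally invariant. In the strip model it is constant along the midline, by translation invariance. $\square$

### 5.2 Occupation numbers

Let $\mathbf n=(n_0,\dots,n_d)$ have sum $N$ or $N+1$, and put $t_i=n_i-N\tau_i-\ell_i$. Write $\mathbb E_{\mathsf f}$ for expectation with the weight $e^{\mathsf f}\mu$, and $\mathbb E_{\mathbf n,\mathsf f}$ for the same conditioned on $\mathbf n$. We omit $\mathsf f$ when it is zero.

Call $\mathbf n$ *heavy* if $\mathbb P(\mathbf n)\ge N^{-D}$. The exponent $D$ is arbitrary, and all estimates are uniform for fixed $D$. By Lemma 3.3, a heavy $\mathbf n$ has $\mathbf t=O(\log N)$.

A heavy $\mathbf n$ stays heavy for $e^{\mathsf f}\mu$, with a larger exponent. Indeed, Lemma 3.3 gives $\mathbb E[1_{\mathbf n}e^{X_{\mathsf f}}]\ge N^{-C}$. Together with Jensen's inequality, it also gives $\mathbb Ee^{X_{\mathsf f}}\le\exp(\mathbb E_{\mathsf f}X_{\mathsf f})\le N^C$. Consequently

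$$\mathbb E_{\mathbf n,\mathsf f}\,e^{\mathsf M}\le N^C. \tag{5.3}$$

So, when averaging quantities of size $O(N^C\mathsf M^C)$, we may assume that $\sup|h|+|\alpha|\le A\log N$. The error is an arbitrarily high power of $\varepsilon$ if $A$ is large.

**Lemma 5.3.** *Let $\mathbf n$ be heavy. Under $\mathbb E_{\mathbf n,\mathsf f}$, all mixed moments of the variables $\psi_i(\zeta)$, $\zeta\in\partial U_i''$, have polynomial expansions in $(\mathbf t,\mathsf f)$. The leading terms $\bar\psi_i$ of the means solve*

$$\bar\psi_i=(L-\bar h_i)^{\Omega_i}+\alpha_iG_i+c_i(\alpha_i,\bar h_i),\qquad\bar h_i=\mathsf f+\sum_{j\ne i}\bar\psi_j. \tag{5.4}$$

*For $\mathsf f=0$,*

$$\sum_i\bar\psi_i=L^\Omega-L^\Omega(\infty)+\varpi_{\mathbf t},\qquad c_i(\alpha_i,\bar h_i)=\varpi_{\mathbf t}|_{\Gamma_i}-L^\Omega(\infty). \tag{5.5}$$

*Proof.* The system (5.4) says two things. First, $\bar\psi_i$ is harmonic in $\Omega_i\cap\mathbb C$ and equals $\alpha_i\log|\zeta|+o(1)$ at infinity. Second, $\sum\bar\psi_j-(L-\mathsf f)^\Omega$ is constant on $\Gamma_i$, the constant being $c_i(\alpha_i,\bar h_i)$.

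The fluxes and the behaviour at infinity determine such a sum uniquely, and Green's formula recovers its summands. So (5.4) has a unique solution. It is continuous and affine in $(\mathbf t,\mathsf f)$, and it satisfies (5.5) for $\mathsf f=0$.

Average Lemma 5.2. The true means then satisfy (5.4) with additional terms on the right,

$$\mathcal E_i\sim\sum_{m\ge1}\varepsilon^m\,\mathbb E_{\mathbf n,\mathsf f}\,P_m\Big(\mathsf f+\sum_{j\ne i}\psi_j,\ \alpha_i\Big).$$

Equivalently, the functions $\mathbb E_{\mathbf n,\mathsf f}\psi_i-\mathcal E_i$ solve (5.4) with $\mathsf f$ replaced by $\mathsf f+\sum_{j\ne i}\mathcal E_j$ on $U_i'$. So the means equal $\bar\psi_i$ plus a fixed continuous linear function of the $\mathcal E_j$. By Poisson's formula outside $U_j''$, each expectation in $\mathcal E_i$ is a finite sum of integrals of mixed moments.

Suppose that all mixed moments have been expanded with error $O(\varepsilon^\lambda)$, uniformly for bounded $\mathsf f$. By (5.3) this holds trivially for $\lambda=-\frac14$. Then the means are expanded with error $O(\varepsilon^{\lambda+3/4})$.

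Up to a constant, $\psi_j(\zeta)$ is the linear statistic of the harmonic function $\log|(\zeta-\cdot)(\bar\zeta-\cdot)|^21_{U_j'}$. The higher cumulants are therefore derivatives of the means in $\mathsf f$ along such directions. By (5.3), derivatives of every order are bounded by powers of $\log N$. The Landau–Kolmogorov interpolation inequality thus allows us to differentiate the expansion, losing an arbitrarily small power of $\varepsilon$.

Hence all mixed moments are expanded with error $O(\varepsilon^{\lambda+1/2})$. Each coefficient in this recursion depends only on coefficients of lower order, so induction completes the proof. $\square$

**Proposition 5.4.** *Consider $N$ particles, and choose $\mathbf n^0$ with $\mathbf t^0$ bounded. Every $\mathbf n$ with $|\mathbf t|\le A\sqrt{\log N}$ is heavy. For these $\mathbf n$,*

$$\frac{\mathbb P(\mathbf n)\,e^{2I(\mathbf t)}}{\mathbb P(\mathbf n^0)\,e^{2I(\mathbf t^0)}}$$

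*has a polynomial expansion in $(\mathbf t,\mathbf t^0)$ with leading term $1$. Given $D$, the remaining $\mathbf n$ have total probability $O(N^{-D})$ if $A$ is large.*

*Proof.* Let $\mathbf n^+$, with corresponding $\mathbf t^+$, be obtained from $\mathbf n$ by adding a particle to $U_i$. Let $Z(\mathbf n)$ be the contribution of $\mathbf n$ to the partition function. For any event $\mathcal B$ determined by the particles outside $U_i$,

$$Z(\mathbf n^+)\,\mathbb P_{\mathbf n^+}(\mathcal B)=Z(\mathbf n)\,\mathbb E_{\mathbf n}\big[\beta_{n_i}(\mu_h)1_{\mathcal B}\big].$$

Take $\mathcal B=\{\sup|h|\le A\log N\}$. By (5.2) and Lemma 3.3, if one of $\mathbf n$ and $\mathbf n^+$ is heavy, then so is the other. Assume this is the case.

Let $\mathsf f=4(G_i+\log\operatorname{cap}D_i)$ on $U'\setminus U_i'$, and $\mathsf f=0$ on $U_i'$. Then $h^{\Omega_i}(\infty)=X_{\mathsf f}$. So $c=c_i(\alpha_i+2,h)$ differs from $X_{\mathsf f}$ by a deterministic quantity. By (5.2) and Lemma 5.3, the ratio $Z(\mathbf n^+)/Z(\mathbf n)$ equals $C_*\varepsilon\,\mathbb E_{\mathbf n}e^c$ times a polynomial expansion with leading term $1$. Furthermore,

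$$\log\mathbb E_{\mathbf n}e^c=\int_0^1\mathbb E_{\mathbf n,x\mathsf f}\,c\;dx$$

has a polynomial expansion.

The leading term of the integrand is affine in $x$, so its integral is the mean of its endpoint values. The solutions of (5.4) for $(\mathbf n,\mathsf f)$ and for $(\mathbf n^+,0)$ differ only in the $i$-th component, by $4(G_i+\log\operatorname{cap}D_i)$. Also $c$ is the mean of $c_i(\alpha_i,h)$ and $c_i(\alpha_i+4,h)$. By (5.5), the leading term of $\log\mathbb E_{\mathbf n}e^c$ is therefore

$$\tfrac12\big(\varpi_{\mathbf t}+\varpi_{\mathbf t^+}\big)\big|_{\Gamma_i}-L^\Omega(\infty)=-2I(\mathbf t^+)+2I(\mathbf t)-L^\Omega(\infty).$$

Here we used that $I$ is quadratic with $\partial_{t_i}I=-\frac12\varpi_{\mathbf t}|_{\Gamma_i}$.

The constants $C_*\varepsilon$ and $L^\Omega(\infty)$ do not depend on $i$. Start from a heavy $\mathbf n$, add a particle to one $U_i$, and remove a particle from another. Then $\log\mathbb P(\mathbf n)+2I(\mathbf t)$ changes by a polynomial expansion with leading term $0$.

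Join a heavy $\mathbf n$ to $\mathbf n^0$ by $O(\log N)$ such moves, staying at bounded distance from the segment between them. By convexity, $I\le I(\mathbf t)+O(\log N)$ along this path. Inductively, all its points are heavy with a common exponent, and so $\mathbb P(\mathbf n)\asymp e^{-2I(\mathbf t)}\mathbb P(\mathbf n^0)$.

The $\mathbf n$ that are not heavy have total probability $O(N^{d-D})$. It follows that $\mathbb P(\mathbf n^0)\asymp1$, and that heavy $\mathbf n$ satisfy $|\mathbf t|=O(\sqrt{\log N})$. This proves the last assertion.

Conversely, any $\mathbf n$ with $|\mathbf t|\le A\sqrt{\log N}$ is reached from $\mathbf n^0$ by adjusting $n_1,\dots,n_d$ in turn. On this path $I=O(\log N)$, so the same induction applies. Sums of polynomials along such a path are polynomials in its endpoints, which gives the expansion. $\square$

We are now ready to prove the main results.

*Proof of Theorems 2.1 and 2.2.* The function $R_{N,k}$ is the average of the conditional correlation function of Proposition 4.4. By (3.3), the latter is $O(N^{3k})$ for all $(h,\alpha)$. By (5.3) and Lemma 5.3, its average given a heavy $\mathbf n$ has a polynomial expansion in $\mathbf t$.

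Next we sum over $\mathbf n$ using Proposition 5.4, and divide by the total mass. The coefficients of the resulting expansion are polynomials in $\mathbf t^0$ and in the moments of the discrete Gaussian law proportional to $e^{-2I}$ on $\mathbb Z^d+\mathbf t^0$. They are therefore smooth functions of $\mathbf t^0$.

Choose $\vartheta\in C_c^\infty(\mathbb R^d)$ whose integer translates sum to $1$, and average over $\mathbf n^0$ with weights $\vartheta(\mathbf t^0)$. The coefficients become smooth periodic functions of $N\boldsymbol\tau$. This proves Theorem 2.1.

In Proposition 4.4 the leading term is deterministic, and the first correction is affine in $b(h,\alpha)$. So only the leading term of $\mathbb E\,b(h,\alpha)$ is needed. Given $\mathbf n$, (5.4) and (5.5) show that the leading term of the mean of $L^{\Omega_0}+v$ is

$$\bar\psi_0+\bar h_0-c_0(\alpha_0,\bar h_0)=L^\Omega+\varpi_{\mathbf t}+\text{const}.$$

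By Proposition 5.4, the leading term of $\mathbb E\,\mathbf t$ is $\mathbf m(N\boldsymbol\tau+\boldsymbol\ell)$. This gives (2.1) and proves Theorem 2.2. $\square$

*Proof of Corollary 2.3.* The function $\mathcal R_1(\kappa[P_b])-\mathcal R_1(\kappa[0])$ is real-analytic in $z=x+iy$ and linear in $(\gamma,\delta,b)$. It suffices to show that it vanishes identically only if $\gamma=\delta=b=0$.

Substitute $u=x+t$ and $u'=x+t'$, and let $x\to-\infty$. The function becomes a polynomial in $x$ plus $o(1)$. The coefficient of $x$ is a non-zero constant times

$$\delta\,y\iint_{\mathbb R^2}\big(2t^2+2t'^2+\tfrac12\big)e^{-2t^2-2t'^2}\sin(4y|t-t'|)\,dt\,dt'.$$

The integral is non-zero for small $y\ne0$, so $\delta=0$. Then (2.3) vanishes for $w=\bar z$, and hence identically. Divide (2.3) by $e^{z^2+w^2}$ and let $w\to-\infty$. This gives $2\gamma z^2-\frac54\gamma+\frac32b\equiv0$, so $\gamma=b=0$. $\square$
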